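\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\size}{size}

\begin{document}

\title[Three closed magnetic geodesics]{Three closed magnetic geodesics on closed surfaces of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed oriented surface $(M,g)$ of positive genus carries at least three Alexandrov embedded closed curves of prescribed geodesic curvature $k>0$, and at least $4-\chi(M)$ if they are nondegenerate, provided $K_g+k\min k>0$. The same is true if $K_g+(\min k)^2\ge0$, with the horocycle flow as the only exception. Both numbers are optimal.
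\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected, oriented surface with Gaussian curvature $K_g$, let $J_g$ be the rotation by $\pi/2$, and let $k\in C^\infty(M)$ be positive. The trajectories of a charge in the magnetic field $k$, called \emph{magnetic geodesics}, solve
\begin{equation}\label{eq:mag}
D_{t,g}\dot\gamma=k(\gamma)J_g\dot\gamma .
\end{equation}
Each nonconstant trajectory stays in an energy level $E_c=\{|V|_g=c\}\subset TM$. Curves of constant speed and geodesic curvature $k$ solve
\begin{equation}\label{eq:main}
D_{t,g}\dot\gamma=|\dot\gamma|_g\,k(\gamma)J_g\dot\gamma ,
\end{equation}
so the magnetic geodesics in $E_c$ are the curves of curvature $k/c$. We are interested in the number of closed solutions, counted up to reparametrization.

For small $c$ there are at least three closed magnetic geodesics in $E_c$ if $M$ has positive genus, and at least
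\[
4-\chi(M)=2\,\mathrm{genus}(M)+2
\]
if they are nondegenerate. This is due to Arnold and Ginzburg \cite{Ar,Gi87}. On a flat torus the same bounds hold for every $c$, by the Conley--Zehnder theorem \cite{CZ,Ar}. Arnold asked whether they persist for general surfaces and energies (see \cite{ArP,Gi96}). Some hypothesis is needed.

\begin{example*}[Horocycle flow \cite{He,Gi96}]
Let $K_g\equiv-1$ and $k\equiv1$. Then $E_1$ contains no closed magnetic geodesic, and for $c>1$ the level $E_c$ contains no contractible one.
\end{example*}

More is now known at low energy; see \cite{GGM} and the survey in \cite{ABM}. Beyond the perturbative range, there is a contractible closed orbit at almost every energy below Ma\~n\'e's critical value \cite{Me}. There is one at every such energy with $c^2K_g+k^2>c|\nabla k|$ \cite{As}. The work closest to ours is that of Schneider \cite{S}, which needs no bound on $\nabla k$ and concerns the following class of curves.

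\begin{definition}
A closed immersed curve $\gamma$ is \emph{oriented Alexandrov embedded} if it extends to an immersion of the closed unit disc such that $J_g\dot\gamma$ is an inner normal.
\end{definition}

Such a curve lifts to a curve of turning number one in the universal cover $\tilde M$, so it is not a multiple cover. Schneider's theorem states that if $\chi(M)<0$, $K_g\ge-K_0$ and $k>\sqrt{K_0}$, then \eqref{eq:main} has an oriented Alexandrov embedded solution, and at least $-\chi(M)$ of them if they are all nondegenerate. Here a unit speed solution is \emph{nondegenerate} if the Jacobi equation
\[
w''+\big(K_g+k^2-dk(J_g\dot\gamma)\big)w=0
\]
has no nontrivial solution with the period of $\gamma$. His proof computes a degree, and so it detects only the Euler characteristic. We obtain Arnold's numbers, under a weaker hypothesis.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed, connected, oriented surface with $\chi(M)\le0$, let $k\in C^\infty(M)$ be positive, and put $\beta=\min k$. Assume that one of the following holds:
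\begin{enumerate}
\item[(i)] $K_g+\beta k>0$;
\item[(ii)] $K_g+\beta^2\ge0$, and $K_g+k^2$ does not vanish identically.
\end{enumerate}
Then \eqref{eq:main} has at least three oriented Alexandrov embedded solutions. If all such solutions are nondegenerate, there are at least $4-\chi(M)$ of them.
\end{theorem}

Applying (ii) to $k/c$ gives

\begin{corollary}
Let $\chi(M)\le0$, $K_0>0$, $K_g\ge-K_0$ and $k\ge\sqrt{K_0}$. Let $0<c\le1$, and if $c=1$ exclude the case $K_g\equiv-K_0$, $k\equiv\sqrt{K_0}$. Then $E_c$ contains at least three oriented Alexandrov embedded closed magnetic geodesics, and at least $4-\chi(M)$ if they are all nondegenerate.
\end{corollary}

By the example, the exception is necessary and the range of $c$ cannot be enlarged. The numbers cannot be improved either.

\begin{theorem}\label{thm:sharp}
On every closed oriented surface with $\chi(M)\le0$ there is a pair $(g,k)$ with $K_g+\beta^2>0$ and exactly three oriented Alexandrov embedded solutions. There is another such pair with exactly $4-\chi(M)$ of them, all nondegenerate.
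\end{theorem}

We make no claim about other energies below Ma\~n\'e's critical value.

The proof is a min-max argument for the action $L(\partial D)-\int_Dk$ of immersed discs $D$. Min-max among embedded regions may lead to curves with nodes \cite{KL,ZZ}. Immersed discs avoid this, but they can wind around a small hole, and the collapse of the hole creates a branch point. We deal with this by identifying the overlapping sheets at the moment the hole closes. The construction resembles envelopes of Riemann domains and Stallings' folding of graphs \cite{St}. The main point is that the identification does not increase the action, unless the disc already contains a region of negative action.

Section \ref{s:prel} contains this folding inequality and the consequences of the curvature hypothesis. In Section \ref{s:space} we build a space of discs in which folding is continuous. In Section \ref{s:def} we study two deformations, a dilation and a local inward push. Section \ref{s:comp} shows that one of them lowers the action unless we are at a solution. Nondegenerate solutions are analyzed in Section \ref{s:local}, and the two theorems are proved in Section \ref{s:exist}.

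\section{Preliminaries}\label{s:prel}

We assume the hypotheses of Theorem \ref{thm:main} and write $K=K_g$. Length is denoted by $L$ and area by $|\cdot|$.

A \emph{domain} is a connected surface $U$ without boundary together with a local diffeomorphism $\pi_U:U\to M$. We pull back $g$, $k$ and the orientation to $U$. A \emph{morphism} $U\to V$ is a continuous map commuting with the projections. Morphisms are local isometries, and two morphisms that agree at one point are equal.

A subset $S\subset V$ has \emph{margin} $t$ if for every $p\in S$ every path of length less than $t$ starting at $\pi_V(p)$ lifts to a path starting at $p$. If $S$ is moreover compact, its closed $r$-neighborhoods are compact for $r<t$. Results on complete surfaces apply to these neighborhoods, after changing the metric outside a compact set.

A simply connected domain is a plane. The \emph{filling} $\hat S$ of a compact connected set $S$ in it is the union of $S$ and the relatively compact components of its complement. It has the same margin as $S$.

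A \emph{region} is a compact subsurface of a domain with piecewise smooth boundary. A \emph{disc} is a simply connected region with smooth boundary; we identify it with its interior, which is a domain. We shall say so when we allow piecewise smooth or Lipschitz boundaries. Boundaries are oriented with the disc on their left, so that they project precisely to the oriented Alexandrov embedded curves. A disc is \emph{generic} if the only self-intersections of this projection are transversal double points. We put
\[
A(D)=L(\partial D)-\int_Dk,\qquad G(D)=2\pi-\int_DK-\int_{\partial D}k .
\]
By the Gauss--Bonnet formula, $G(D)=0$ if $\partial D$ solves \eqref{eq:main}.

\begin{definition}
A domain $U$ is \emph{light} if
\begin{equation}\label{eq:light}
\int_Ukf\le\int_U|\nabla f|\qquad\text{for all }0\le f\in C_c^\infty(U),
\end{equation}
and \emph{heavy} otherwise.
\end{definition}

By the coarea formula, $U$ is light if and only if all its regions have $A\ge0$. For a disc, \eqref{eq:light} extends to functions of bounded variation, with the jump along the boundary included on the right. If $U\to V$ is a morphism and $U$ is heavy, then $V$ is heavy, as one sees by summing $f$ over the fibres.

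We use the following theorem of Hartman \cite[Sec.~6]{Ha}; see also \cite[Sec.~4.4]{SST}. For a smooth disc $\Omega$ in a complete plane there is an open set of values $r$, of full measure, for which the points at signed distance $r$ from $\partial\Omega$ form finitely many disjoint piecewise smooth Jordan curves, depending smoothly on $r$. We call these values \emph{ordinary}.

\begin{lemma}\label{l:par}
Let $\Omega$ be a disc with margin $t<\infty$ in a simply connected domain.
\begin{enumerate}
\item Let $\Omega_r$ be the filled closed $r$-neighborhood of $\Omega$. On the ordinary values $r\in[0,t)$ we have $\frac{d}{dr}A(\Omega_r)\le G(\Omega_r)$, and $A(\Omega_r)-Cr$ is nonincreasing for some $C$.
\item Let $\Omega_{-r}\subset\Omega$ be the set of points at distance more than $r$ from $\partial\Omega$. Then $\frac d{dr}L(\partial\Omega_{-r})\le\int_{\Omega_{-r}}K$ in the sense of distributions.
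\end{enumerate}
\end{lemma}

\begin{proof}
All corners of $\Omega_r$ are concave. A corner of exterior angle $-\vartheta$ contributes $-2\tan(\vartheta/2)\le-\vartheta$ to the derivative of $L(\partial\Omega_r)$, and the smooth arcs contribute their total curvature. By Gauss--Bonnet the derivative is at most $2\pi-\int_{\Omega_r}K$.

The points of $\partial\Omega$ from which a minimizing normal segment reaches $\partial\Omega_r$ form a set that decreases with $r$. The length $L(\partial\Omega_r)$ is the integral over this set of the Jacobian of the normal exponential map, which is nonnegative there and Lipschitz in $r$. As $\int_{\Omega_r}k$ increases, (1) follows. The proof of (2) is the same, because the components of $\Omega_{-r}$ are discs with convex corners.
\end{proof}

\begin{lemma}\label{l:curv}
There is a heavy disc in $\tilde M$. There are $r_0>0$ and $0\le\beta'<\beta$ such that every light disc $D$ has inradius less than $r_0$ and satisfies
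\begin{equation}\label{eq:curv}
-\int_DKf\le\beta'\int_D|\nabla f|\qquad\text{for all }0\le f\in C_c^\infty(D).
\end{equation}
In particular, for light discs,
\begin{equation}\label{eq:G}
G(D)\le2\pi-(\beta-\beta')L(\partial D).
\end{equation}
\end{lemma}

\begin{proof}
In both cases (i) and (ii), the function $K+\beta k$ is nonnegative and not identically zero. Moreover
\[
G(D)\le2\pi-\int_D(K+\beta k)-\beta A(D).
\]
If $\tilde M$ were light, the filled neighborhoods $\Omega_r$ of a disc in $\tilde M$ would satisfy $G(\Omega_r)\to-\infty$. Lemma \ref{l:par} would then give $A(\Omega_r)\to-\infty$, a contradiction. So there is a heavy disc $D_*\subset\tilde M$. Any point of $M$ is joined to the projections of the points of $D_*$ by a continuous family of paths of bounded length. Hence $D_*$ has a morphism to every domain containing a point of large margin. This bounds the inradius of light discs.

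In case (i) we have $K\ge-\beta'k$ for some $\beta'<\beta$, and \eqref{eq:curv} follows from \eqref{eq:light}.

In case (ii), first let $\Omega\subset D$ be a disc. Put $\ell(r)=L(\partial\Omega_{-r})$ and $F(r)=-\int_{\Omega_{-r}}K$. Then $\ell'\le-F$ and $F'\ge-\beta^2\ell$, so
\[
\beta\ell(r)\sinh\beta(r_0-r)-F(r)\cosh\beta(r_0-r)
\]
is nonincreasing on $[0,r_0]$. It vanishes at $r_0$. Hence $-\int_\Omega K\le\beta_1L(\partial\Omega)$, where $\beta_1=\beta\tanh\beta r_0<\beta$. Now let $R\subset D$ be a smooth connected region and $H=\hat R\setminus R$. Then
\begin{align*}
-\int_RK&\le\beta_1L(\partial\hat R)+|H|\max|K|,\\
-\int_RK&\le\beta\int_Rk\le\beta L(\partial\hat R)-\beta^2|H| .
\end{align*}
A convex combination with a small fixed weight on the first line gives $-\int_RK\le\beta'L(\partial R)$ with $\beta'<\beta$. The coarea formula yields \eqref{eq:curv}. Letting $f$ tend to $1$ gives \eqref{eq:G}.
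\end{proof}

The next lemma is the folding inequality.

\begin{lemma}\label{l:fold}
Let $D$ be a light generic disc and $\iota:D\to V$ a morphism defined up to the boundary. Put $R=\iota(D)$. Then
\begin{align*}
\int_Dk-\int_Rk&\le L(\partial D)-L(\partial R),\\
-\int_DK+\int_RK&\le\beta'\big(L(\partial D)-L(\partial R)\big).
\end{align*}
In particular $A(R)\le A(D)$.
\end{lemma}

\begin{proof}
Let $u(z)=\#\iota^{-1}(z)$, and consider the piecewise constant function
\[
f=1-\frac1{u\circ\iota}\quad\text{on }D .
\]
Its sum over the fibre of $z\in R$ is $u(z)-1$. So the two left hand sides are $\int_Dkf$ and $-\int_DKf$.

Take an arc of $\iota(\partial D)$ across which $u$ jumps from $m$ to $m+1$. If $m=0$, the arc belongs to $\partial R$, and $f$ has no jump over it. If $m\ge1$, then $f$ jumps by $\frac m{m+1}$ on the boundary sheet and by $\frac1m-\frac1{m+1}$ on each of the $m$ interior sheets. These jumps add up to $1$. Hence the total variation of $f$ is $L(\partial D)-L(\partial R)$. Now apply \eqref{eq:light} and \eqref{eq:curv}.
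\end{proof}

Along a closed curve $\gamma$ we use Fermi coordinates $(s,y)$, with $y$ increasing in the direction $-J_g\dot\gamma$. Part (1) below is a variant of a lemma in \cite{S2}.

\begin{lemma}\label{l:disc}
Let $\gamma$ be a closed solution of \eqref{eq:main}.
\begin{enumerate}
\item There is $\eps>0$ with the following property. If a Lipschitz disc $\Omega$ is bounded by a graph $y=h(s)$ with $|h|<\eps$, then $\gamma$ bounds a disc $D$. Moreover, $\Omega$ and $D$ arise from one disc with an embedded collar $\{|y|\le\eps\}$, by removing $\{y>h\}$ and $\{y>0\}$ respectively.
\item If $\gamma$ bounds a disc of positive action, it bounds no other disc.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $\eps$ such that the parallel curves with $|y|\le\eps$ are immersed and have positive curvature. Attach $\{h\le y\le\eps\}$ to $\Omega$. In the resulting disc, move the boundary inward through its parallel curves. If they ceased to be embedded for some $y\ge-\eps$, two branches would first touch with opposite inner normals. Each branch bends toward its inner normal, so they would cross, which is impossible at a first contact. Thus the collar is embedded.

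(2) Since $\pi_2(M)=0$, all discs bounded by $\gamma$ have the same action. Let $D$ be one of them, and run the curve shortening flow from $\partial D$. The curvature stays positive, so the curves bound strictly decreasing discs $D_\tau\subset D$. Since $K\ge-\beta k$,
\[
-\frac d{d\tau}|D_\tau|=2\pi-\int_{D_\tau}K=\int_{\partial D}k+\int_{D\setminus D_\tau}K\ge\beta A(D)>0 .
\]
So the flow exists only for a finite time. By Grayson's theorem \cite{Gr}, an embedded curve with finite existence time shrinks to a point. Hence the flow sweeps out $D$. Its projection to $M$ depends only on $\gamma$, and therefore so does $D$.
\end{proof}

\section{The space of discs}\label{s:space}

We first enlarge a domain by a given amount, identifying sheets only when this is forced.

\begin{lemma}\label{l:dil}
For every domain $U$ and $t>0$ there are a domain $U^t$ and a morphism $U\to U^t$ with the following properties.
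\begin{enumerate}
\item The image of $U$ has margin $t$, and every point of $U^t$ is at distance less than $t$ from it.
\item Every morphism $U\to V$ whose image has margin $t$ factors uniquely through $U^t$.
\end{enumerate}
Moreover $(U^s)^t=U^{s+t}$, and $U^t$ is simply connected if $U$ is.
\end{lemma}

\begin{proof}
Consider the pairs $(p,c)$, where $p\in U$ and $c$ is a path in $M$ of length less than $t$ starting at $\pi_U(p)$. For each morphism $j:U\to V$ as in (2), for instance $j=\pi_U$, let $e_j(p,c)$ be the endpoint of the lift of $c$ starting at $j(p)$. Let $U^t$ be the set of pairs, where two are identified if all $e_j$ agree on them.

Prolonging $c$ by radial segments gives a section of $U^t\to M$ over a small convex ball around the endpoint of $c$. Its composition with every $e_j$ is continuous. Hence two such sections that agree at a point agree on the whole intersection of their balls. They therefore make $U^t$ a Hausdorff surface with a local diffeomorphism to $M$. Constant paths define the map $U\to U^t$, and the initial pieces of $c$ define a lift of $c$. This shows that $U^t$ is connected and proves (1). The maps $e_j$ give (2).

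The image of $U$ in $(U^s)^t$ has margin $s+t$, and the image of $U^s$ in $U^{s+t}$ has margin $t$. So (2) gives mutually inverse morphisms. If $U$ is simply connected, $U\to U^t$ lifts to the universal cover of $U^t$, with margin $t$. By (2) this cover has a section, so it is trivial.
\end{proof}

We put $U^0=U$. A morphism $U\to V$ induces a morphism $U^t\to V^t$. The map $U\to U^t$ need not be injective: sheets that wind around a tiny hole are identified.

Let $\cX$ be the set of isomorphism classes of simply connected domains with a base point. Discs in $\cX$ always carry a base point, which we usually omit from the notation. For $x=(U,p)$ and $x'=(U',p')$ write $x\preceq_tx'$ if some morphism $U\to U'^{\,t}$ takes $p$ to a point at distance less than $t$ from the image of $p'$. By Lemma \ref{l:dil},
\[
d(x,x')=\inf\{t>0:\ x\preceq_tx'\text{ and }x'\preceq_tx\}
\]
is a pseudometric with values in $[0,\infty]$. It is an interleaving distance, of the kind used in persistence theory. We have
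\[
d(x^t,x'^{\,t})\le d(x,x'),\qquad d(x^s,x^t)\le|s-t| .
\]
We denote the completion of $\cX$ by $\bar\cX$.

Locally, elements of $\cX$ can be compared inside one surface. Let $D$ be a disc and let $D\to V$ be a morphism to a simply connected domain, with image of margin $t$, where $t$ is less than the injectivity radius of $M$. If $d(x,D)<t/4$, we get a morphism
\[
\iota_x:x\to D^{t/4}\to V .
\]
It is the only morphism taking the base point of $x$ into the ball of radius $t$ around the image of the base point of $D$, because this ball projects injectively to $M$. We call $V$ a \emph{chart} for these $x$. The closure $Z(x)$ of the image of $\iota_x$ is compact and connected. By the uniqueness of $\iota_x$, the image of the base point and the set $Z(x)$ are locally $1$-Lipschitz in $x$, the latter in the Hausdorff distance. So both extend to the completion.

If $\phi$ is a compactly supported diffeomorphism of $V$, we write $\phi x$ for the surface $x$ with the new projection $\pi_V\circ\phi\circ\iota_x$.

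\begin{lemma}\label{l:cont}
For a smooth finite dimensional family $\phi_w$ of such diffeomorphisms, $(w,x)\mapsto\phi_wx$ is continuous. If $\phi_s$ is the flow of a vector field of norm at most $1$, then $d(\phi_sx,x)\le|s|$.
\end{lemma}

\begin{proof}
If the tracks of an isotopy from $\phi$ to $\phi'$ have length less than $\delta$, then lifting them gives $d(\phi x,\phi'x)\le\delta$. It remains to prove continuity in $x$ for fixed $\phi$.

Let $\Lambda$ be a Lipschitz constant of $\phi$, and let $d(x,x')<\delta$ with $\delta$ small. The domain $W=(\phi x')^{\Lambda\delta}$ has a morphism $j$ to $V$ extending $\phi\circ\iota_{x'}$. If we give $W$ the projection $\pi_V\circ\phi^{-1}\circ j$, then the image of $x'$ in it has margin $\delta$. So we obtain a map $x\to x'^{\,\delta}\to W$, whose composition with $\phi^{-1}\circ j$ is $\iota_x$. With the original projection of $W$, this map shows that $\phi x\preceq_{\Lambda\delta}\phi x'$. By symmetry, $d(\phi x,\phi x')\le\Lambda\delta$.
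\end{proof}

\begin{lemma}\label{l:tot}
The light discs with $L(\partial D)\le L_0$ form a totally bounded subset of $\cX$.
\end{lemma}

\begin{proof}
These discs have diameter at most $L_0+2r_0$. Given a small $t$, cover $M$ by finitely many convex balls of diameter less than $t$. Let $Q\subset D^t$ be the union of those lifts of the balls that meet the image of $D$. Thus $D\to Q\to D^t$.

A lift meets at most one lift of each ball. Every lift in $Q$ is joined to one containing the base point by a chain of boundedly many lifts. So the number of lifts in $Q$ is bounded. As $Q$ is determined by their pattern of intersections, there are finitely many possibilities for $Q$. Two discs with the same $Q$, and with base points in the same lift, are at distance at most $t$.
\end{proof}

We now define the functional. Put $A_0(D)=A(D)$ if $D$ is light and $A_0(D)=0$ if $D$ is heavy. Let
\[
\cA(x)=\lim_{\delta\to0}\ \inf\{A_0(D):\ D\text{ a generic disc},\ d(D,x)<\delta\}\in[0,\infty].
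\]
Then $\cA$ is lower semicontinuous. Approximating from inside by generic discs, we see that $\cA(D)\le A_0(D)$ for all piecewise smooth discs. Let $\cX^b=\{\cA\le b\}$, and let $\cH\subset\cX^0$ be the closure in $\cX$ of the set of heavy discs.

Let $\size(x)$ be the diameter of the image of a morphism $x\to\tilde M$. This function is $2$-Lipschitz. Fix $\rho>0$ so small that the following hold in $\tilde M$: balls of radius at most $3\rho$ are convex, their boundaries have curvature greater than $\max k$, and on each of them the magnetic form $k\,dV_g$ has a primitive of norm at most $\frac12$. Discs of size less than $3\rho$ are then light and satisfy $A\ge\frac12L\ge\size$. Hence
\begin{equation}\label{eq:small}
\cA(x)\ge\size(x)\qquad\text{if }\size(x)<3\rho .
\end{equation}
We shall work relative to the set
\[
\cY=\cH\cup\cY_0,\qquad\cY_0=\{x:\ \size(x)\le\rho,\ \cA(x)\le\rho/2\}.
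\]

\section{Two deformations}\label{s:def}

Fix a level $a\ge\rho$.

\begin{definition}\label{d:reg}
A point $\xi\in\bar\cX$ is \emph{regular} if there are $0<\sigma<\rho/4$ and a continuous map $(s,x)\mapsto\Phi_sx\in\cX$, defined for $0\le s\le\sigma$ and for $x\in\cX$ with $d(x,\xi)<\sigma$, with the following properties. We have $\Phi_0x=x$ and $d(\Phi_sx,x)\le s$, points of $\cY$ stay in $\cY$, and
\begin{equation}\label{eq:dec}
\cA(\Phi_sx)\le\max\{\cA(x)-\sigma s,\ a-\sigma\}\qquad\text{whenever }\cA(x)\le a+\sigma .
\end{equation}
\end{definition}

These properties persist if $\sigma$ is decreased. The first deformation is the dilation.

\begin{lemma}\label{l:out}
\begin{enumerate}
\item We have $\cA(x^s)\le\cA(x)+2\pi s$, and $x^s\in\cH$ if $x\in\cH$.
\item Let $\sigma<\rho/4$. Suppose $G(D)\le-\sigma$ for all light generic discs with $d(D,x)<2\sigma$ and $|A(D)-a|<2\sigma$. Then $\Phi_sx=x^s$ satisfies \eqref{eq:dec} for $s\le\sigma$.
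\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a generic disc and $R$ its image in $D^s$. Given $\eps>0$, choose a smooth disc $\Omega\subset D^s$ with $\hat R$ in its interior, with margin $s-\eps$, and with $A(\Omega)\le A(\hat R)+\eps$. Filling holes lowers the action. So if $D$ is light, Lemma \ref{l:fold} gives $A(\Omega)\le A(D)+\eps$.

Consider the discs $\Omega_r$ of Lemma \ref{l:par} for ordinary $r<s-\eps$. The morphisms $D^r\to\Omega_r\to D^s$ show that
\[
d(\Omega_r,D)\le s,\qquad d(\Omega_r,D^s)\le s-r .
\]
If $D$ or some $\Omega_r$ is heavy, then all later $\Omega_r$ are heavy. As long as they are light, $G(\Omega_r)\le2\pi$ by \eqref{eq:G}. In all cases, Lemma \ref{l:par} gives
\[
A_0(\Omega_r)\le A_0(D)+\eps+2\pi r .
\]
Let $r\to s-\eps$, then $\eps\to0$, and then $D\to x$ with $A_0(D)\to\cA(x)$. Lower semicontinuity gives the inequality in (1). If $x\in\cH$, we take $D$ heavy and obtain $x^s\in\cH$.

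In (2) we may assume that $A_0(D)+\eps<a+2\sigma$ and $d(\Omega_r,x)<2\sigma$. By approximation from inside, the hypothesis on $G$ applies to the light discs $\Omega_r$. Hence
\[
A_0(\Omega_r)\le\max\{A_0(D)+\eps-\sigma r,\ a-\sigma\},
\]
and we pass to the limit as before.
\end{proof}

A point $z$ of a compact set $Z$ in a domain is a \emph{convex point} if there is a smooth function $h$ near $z$ with
\[
|\nabla h|\equiv1,\qquad h(z)=0,\qquad h\le0\text{ on }Z,\qquad\Delta h(z)>k(z).
\]
In other words, a curve of curvature greater than $k$ touches $Z$ from outside. At such a point we use a vector field familiar from the maximum principle for varifolds \cite{Wh}.

\begin{lemma}\label{l:in}
If $Z(\xi)$ has a convex point in some chart, then $\xi$ is regular.
\end{lemma}

\begin{proof}
Write $Z=Z(\xi)$. After slightly lowering the curvature of the touching curve, we find a ball $B$ around $z$ and $\sigma_1>0$ such that $\Delta h\ge k+\sigma_1$ on $\bar B$ and $h<0$ on $Z\cap\bar B\setminus\{z\}$. Choose $\delta>0$ with $h\le-2\delta$ on $Z\cap(\bar B\setminus\frac12B)$.

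Let $\psi(h)=\exp(-1/(h+\delta))$ for $h>-\delta$ and $\psi(h)=0$ otherwise. If $\delta$ is small, then $\psi'\ge\psi\max_{\bar B}\Delta h$ for $h\le\delta$. Put
\[
X=-\zeta\,\psi(h)\nabla h,
\]
where $\zeta$ is a cutoff function supported in $B$ and equal to $1$ on $\frac12B$. There is a neighborhood $N$ of $Z$ such that $\zeta\psi(h)=\psi(h)$ and $h<\delta$ on $N\cap B$.

Take a curve in $N$ with unit tangent $T$ and outer normal $\nu$, and put $q=\langle T,\nabla h\rangle^2$. In $B$, the integrand of the first variation of the action is
\begin{align*}
\langle\nabla_TX,T\rangle-k\langle X,\nu\rangle
&=-q\psi'-(1-q)\psi\Delta h+k\psi\langle\nabla h,\nu\rangle\\
&\le-\psi(\Delta h-k)\le-\sigma_1\psi .
\end{align*}
Outside $B$ it vanishes.

Let $\phi_s$ be the flow of $X$. For discs $D$ near $\xi$ and small $s$, we have $\phi_sZ(D)\subset N$. So $\phi_s$ does not increase the action of any region in $D$. In particular it preserves heaviness and does not increase $A_0$. It follows that $\Phi_sx=\phi_sx$ preserves $\cH$ and does not increase $\cA$. By \eqref{eq:small} it also preserves $\cY_0$, for $s<\rho/4$.

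The set $\phi_sZ(D)$ contains points close to $z$ and misses points close to $z$. So the boundary of $\phi_sD$ passes close to $z$. As long as $A(\phi_sD)\ge a/2$, this closed curve has length at least $a/2$, and hence a definite length of it lies in $B\cap\{h>-\delta/2\}$. Thus $A(\phi_sD)$ decreases at a rate bounded away from zero. This gives \eqref{eq:dec}.
\end{proof}

\section{The compactness result}\label{s:comp}

We start with the sets at which no push is possible.

\begin{lemma}\label{l:sub}
Let $R_n$ be connected regions in a simply connected domain, with $L(\partial\hat R_n)\le L_0$. Suppose they converge in the Hausdorff distance to a compact set $Z$ without convex points. For almost every small $r>0$, the filled closed $r$-neighborhood $\Omega$ of $Z$ is a Lipschitz disc with the following properties.
\begin{enumerate}
\item The geodesic curvature of $\partial\Omega$ is a measure $\kappa\le(k+Cr)\,ds$.
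\item For every smooth $f\ge0$ on $M$,
\[
\int_{\partial\Omega}f\le\liminf_{n\to\infty}\int_{\partial\hat R_n}f+C_fr .
\]
\end{enumerate}
Here $C$ depends only on $g$ and $k$, and $C_f$ also on $f$ and $L_0$.
\end{lemma}

\begin{proof}
On a surface, the critical values of the distance function from a closed set form a null set \cite[Sec.~5]{RZ}. For a noncritical value $r$, the boundary of $\Omega$ is locally a Lipschitz graph.

(1) Let $C>\max|K|+\max|\nabla k|$. Suppose a smooth curve of curvature greater than $k(p)+Cr$ touches $\Omega$ from outside at $p$. Then so does one of curvature $k(p)+Cr$. Its inner parallel curve at distance $r$ touches $Z$ from outside at a point $z$ nearest to $p$. By the Riccati equation its curvature there exceeds $k(z)$, which is excluded. So the bound in (1) holds in the viscosity sense. Writing $\Omega$ locally as a subgraph, we see that the graph function is semiconvex. Hence $\kappa$ is a measure, its singular part is nonpositive, and its density is at most $k+Cr$.

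(2) At almost every $p\in\partial\Omega$ the boundary is twice differentiable. There the nearest point $\Pi(p)\in Z$ is the end of the inner normal segment of length $r$. By (1) and the Jacobi equation, $|\Pi'|\ge1-C'r$. Put $m(z)=\#\Pi^{-1}(z)$. The area formula gives
\begin{equation}\label{eq:area}
(1-C'r)\int_{\partial\Omega}f\circ\Pi\le\int_Zfm\,d\mathsf H^1,
\end{equation}
where $\mathsf H^1$ is the one dimensional Hausdorff measure.

Pass to a subsequence that realizes the lower limit in (2), and along which the curves $\partial\hat R_n$, parametrized with constant speed, converge uniformly to a Lipschitz loop $c$ in $Z$. It suffices to show that $c$ passes at least $m(z)$ times through each $z$. Indeed, the right side of \eqref{eq:area} is then at most $\int_cf\le\lim\int_{\partial\hat R_n}f$. Taking $f=1$ bounds $L(\partial\Omega)$, and $|f\circ\Pi-f|\le r\max|\nabla f|$.

Every path from $Z$ to $\partial\Omega$ meets $c$, because $\partial\hat R_n$ separates $R_n$ from $\partial\Omega$ for large $n$. Applied to a normal segment, this settles the case $m(z)=1$.

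Now let $z=\Pi(p_1)=\Pi(p_2)$ with $p_1\ne p_2$. The open balls of radius $r$ around $p_1$ and $p_2$ miss $Z$. The set $Z$ cannot lie, near $z$, in a sector of angle less than $\pi$, since $z$ would be a convex point. It follows that the two normal segments are opposite, so $m(z)=2$. It also follows that $Z$ has points on both sides of their union. This union cuts $\Omega$ into two parts and meets $Z$ only at $z$. By the previous paragraph $c$ enters both parts. So it passes twice through $z$.
\end{proof}

Next we describe the neighborhood of a smooth disc $D$. For small $t$, the domain $D^t$ is $D$ with the collar $\{0<y<t\}$ attached. Let $\cU_\delta(D)$ be the set of $x\in\cX$ at distance less than $\delta$ from $(D,p)$ for some base point $p$.

\begin{lemma}\label{l:near}
Let $D$ be a disc, let $\Sigma=D^t$ with $t$ small, and let $\delta$ be small.
\begin{enumerate}
\item On $\cU_\delta(D)$, the morphisms $\iota_x:x\to\Sigma$ do not depend on $p$. Nonisomorphic discs have disjoint neighborhoods $\cU_\delta$ for small $\delta$.
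\item Let $D_n\in\cU_{\delta_n}(D)$ be generic discs with bounded boundary length, where $\delta_n\to0$. Their images $R_n\subset\Sigma$ converge to $D$ in measure.
\item Suppose in addition that $L(\partial D_n)\to L(\partial D)$. Then suitable constant speed parametrizations of $\partial D_n$ and of $\partial\hat R_n$ converge to $\partial D$ in $H^{1,2}(S^1,\Sigma)$. If the $D_n$ are light, so is $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $t\to0$, morphisms $D\to D^t$ subconverge to a morphism of the closed disc to itself. This has a fixed point, so it is the identity. A morphism close to the inclusion equals it. Hence for small $t$ the inclusion is the only morphism $D\to\Sigma$. Two candidates for $\iota_x$ extend to $x^\delta$ and agree on the image of $D\to x^\delta$, so they are equal. If the neighborhoods of $D$ and $D'$ meet for all $\delta$, the same limit argument gives mutually inverse morphisms between them.

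(2) The sets $R_n$ converge to $D$ in the Hausdorff distance. So $D\setminus R_n$ lies in a shrinking neighborhood of a closed curve of bounded length, and its area tends to zero. Clearly $|\hat R_n\setminus D|\to0$.

(3) By (2) and lower semicontinuity of perimeter, $L(\partial\hat R_n)\to L(\partial D)$. The rest of the image of $\partial D_n$ therefore has length tending to zero. So both sequences of loops converge as currents to the simple curve $\partial D$, and their lengths converge. Every uniform limit is thus $\partial D$ traversed once, and convergence of the lengths makes the convergence strong. Finally, for $0\le f\in C_c^\infty(D)$ we pass to the limit in
\[
\int_{D_n}kf\le\int_{D_n}|\nabla f|+\int_{\partial D_n}f .
\]
The area integrals converge by Stokes' theorem and approximation, and the last term tends to zero.
\end{proof}

Let $\cK_a\subset\bar\cX$ be the closure of the set of pointed light discs that have action $a$ and are bounded by a solution of \eqref{eq:main}.

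\begin{lemma}\label{l:PS}
Every $\xi\in\bar\cX\setminus\cK_a$ is regular.
\end{lemma}

\begin{proof}
Let $\xi$ be a point that is not regular. It is a limit of discs, since otherwise $\cA=\infty$ near $\xi$. By Lemma \ref{l:in}, $Z(\xi)$ has no convex point in any chart. This forces $\size(\xi)>\rho$, since otherwise a circle of radius at most $2\rho$ would touch $Z(\xi)$ from outside. So a neighborhood of $\xi$ misses $\cY_0$. By Lemma \ref{l:out} there must be light generic discs $D_n$ with
\[
D_n\to\xi,\qquad A(D_n)\to a,\qquad\liminf G(D_n)\ge0 .
\]
By \eqref{eq:G} the lengths $L_n=L(\partial D_n)$ are bounded, and we may assume that they converge. Their limit is at least $a$. Below, $C$ denotes constants independent of $n$ and $t$.

Fix a small $t>0$, choose $N$ with $d(D_N,\xi)<t/4$, and use the chart $V=D_N^t$. For large $n$ the image $R_n$ of $D_n$ has margin $3t/4$, and every point of $V$ is within $2t$ of $R_n$. Let $\Omega$ be given by Lemma \ref{l:sub}, with $r<t/8$. For large $n$ we have $R_n\subset\Omega\subset V$, and hence $d(\Omega,\xi)\le2t$.

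\emph{Step 1: $|\Omega\setminus R_n|\le Ct$ for large $n$.}
Let $p\in\Omega\setminus R_n$ have distance $\lambda<2t$ from $R_n$. The points of $\partial\Omega$ are within $2r$ of $R_n$. So they have distance at least $\lambda-2r$ from $p$, and margin $3t/4-2r$. Therefore $p$ has margin $\lambda+t/4$. It follows that $p$ is joined, by geodesics shorter than $3t$, to all points of an arc of length $t/4$ of the image of $\partial D_n$. On the other hand, the points joined to a given point by such geodesics fill an area of at most $Ct^2$. Fubini's theorem gives $\frac t4|\Omega\setminus R_n|\le Ct^2L_n$.

\emph{Step 2: $\partial\Omega$ is almost a solution.}
Put $c_n=\partial\hat R_n$ and $e_n=L_n-L(c_n)\ge0$. Let $\mu\ge0$ be the total mass of $(k+Cr)\,ds-\kappa$ on $\partial\Omega$. By Lemma \ref{l:fold}, Step 1 and Gauss--Bonnet,
\[
2\pi-\int_{D_n}K\le2\pi-\int_\Omega K+\beta'e_n+Ct\le\int_{\partial\Omega}k-\mu+\beta'e_n+Ct .
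\]
Since $\int_{\partial D_n}k\ge\int_{c_n}k+\beta e_n$, we obtain
\begin{align*}
G(D_n)\le Ct-\mu-(\beta-\beta')e_n&-\beta\big[L(c_n)-L(\partial\Omega)\big]\\
&-\Big[\int_{c_n}(k-\beta)-\int_{\partial\Omega}(k-\beta)\Big].
\end{align*}
For large $n$ both brackets are at least $-Ct$, by Lemma \ref{l:sub}, and $G(D_n)\ge-t$. Hence
\[
\mu\le Ct,\qquad e_n\le Ct,\qquad|L_n-L(\partial\Omega)|\le Ct .
\]
By Lemma \ref{l:fold} and Step 1, also $|A(\Omega)-a|\le Ct$.

\emph{Step 3: The limit $t\to0$.}
The curves $\partial\Omega$ have lengths bounded above and below, and $\kappa-k\,ds$ tends to zero in total variation. By Gronwall's inequality, a subsequence converges uniformly, together with its one-sided unit tangents, to a closed solution $\gamma$ of length $\lim L_n$. So these curves are eventually graphs over $\gamma$ of functions tending to zero in the Lipschitz norm. By Lemma \ref{l:disc}, $\gamma$ bounds a unique disc $D$, of action $a$, and $\xi$ is a limit of pointed copies of $D$. By Lemma \ref{l:near}(3), $D$ is light. Thus $\xi\in\cK_a$.
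\end{proof}

We use singular homology with coefficients in $\mathbb Z/2$. Let $\cU_\delta$ be the open $\delta$-neighborhood of $\cK_a$, which is empty if $\cK_a$ is.

\begin{lemma}\label{l:deform}
For every $\delta>0$ there is $0<\eta<\rho/2$ such that every class in $H_*(\cX^{a+\eta},\cY)$ is represented by a sum $z_1+z_2$ of a chain $z_1$ in $\cU_\delta$ and a chain $z_2$ in $\cX^{a-\eta}$.
\end{lemma}

\begin{proof}
By \eqref{eq:G} there is $L_0\ge2\rho$ such that $G\le-1$ on light discs with boundary longer than $L_0$. Let $\cC\subset\bar\cX$ be the closure of the set of the other light discs. It contains $\cY_0$, and it is compact by Lemma \ref{l:tot}. By Lemma \ref{l:PS} we can cover $\cC\setminus\cU_{\delta/3}$ by balls $B_j=B(\xi_j,\sigma_j/3)$, $1\le j\le N$, with $\sigma_j$ and $\Phi^j$ as in Definition \ref{d:reg}.

The complement $B_0$ of these balls and of $\cU_{\delta/3}$ is closed and disjoint from $\cC$, so it has positive distance from $\cC$. By Lemma \ref{l:out}, the dilation $\Phi^0$ has the properties in Definition \ref{d:reg} on a uniform neighborhood of $B_0$, with some constant $\sigma_0$. Let $\sigma=\min_{j\ge0}\sigma_j$.

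Choose continuous functions $\zeta_j:\cX\to[0,1]$, supported in the interior of the domain of $\Phi^j$ and equal to $1$ on a uniform neighborhood of $B_j$. Let $\Psi_s$ be the composition of the maps $x\mapsto\Phi^j_{s\zeta_j(x)}x$ for $0\le j\le N$.

Fix a small $s$ and put $\eta=\sigma s/2$. The homotopy from the identity to $\Psi_s$ preserves $\cX^{a+\eta}$ and $\cY$, and it moves points by at most $(N+1)s<\delta/3$. A point outside $\cU_{\delta/3}$ lies in some $B_j$, so it undergoes $\Phi^j$ for the full time $s$. By \eqref{eq:dec}, $\Psi_s$ maps $\cX^{a+\eta}\setminus\cU_{\delta/3}$ into $\cX^{a-\eta}$. Now subdivide a cycle until each simplex lies in $\cU_{2\delta/3}$ or outside $\cU_{\delta/3}$, and apply $\Psi_s$.
\end{proof}

\section{The local analysis}\label{s:local}

We show that a nondegenerate solution accounts for at most one homology class. Call a disc \emph{strictly light} if \eqref{eq:light} holds with a constant less than $1$ in front of the right hand side.

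\begin{lemma}\label{l:local}
Let $D$ be a strictly light disc of action $a$, bounded by a nondegenerate solution. For every $\delta'>0$ there is $0<\delta<\delta'$ with the following property. For each $b<a$ there is $b'\in[b,a)$ such that the inclusion
\[
\cU_\delta(D)\cap\cX^b\to\cU_{\delta'}(D)\cap\cX^{b'}
\]
factors, up to homotopy, through a sphere or the empty set.
\end{lemma}

\begin{proof}
Take the chart $\Sigma$ of Lemma \ref{l:near} so thin that it is strictly light, with constant $1-\theta_0$. Let $i$ be the index of the second variation of $A$ at $D$ on normal graphs, and let $W$ be its negative eigenspace, so that $\dim W=i$. For small $w\in W$ let $\phi_w$ be a smooth family of compactly supported diffeomorphisms of $\Sigma$, with $\phi_0=\mathrm{id}$ and $\phi_w(s,y)=(s,y+w(s))$ near $\partial D$.

Fix $\eps,\theta>0$ such that, for $|w|\le\eps$, the Hessian of $A(\phi_wD)$ is at most $-2\theta$ and $\phi_w$ moves points of $\cX$ by less than $\delta'/2$. In particular
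\begin{equation}\label{eq:drop}
A(\phi_wD)\le a-\theta\eps^2\qquad\text{for }|w|=\eps .
\end{equation}

\emph{Step 1: Nearby discs of low action.}
Let $D_n\in\cU_{\delta_n}(D)$ be generic discs with $\delta_n\to0$ and $\limsup A(D_n)\le a$. Let $u_n$ be the multiplicity of $D_n\to\Sigma$ and $R_n$ the image. Strict lightness of $\Sigma$, applied to $u_n$ and to $(u_n-1)_+$, gives
\[
A(D_n)\ge\theta_0L(\partial D_n),\qquad
A(D_n)\ge A(R_n)+\theta_0\big(L(\partial D_n)-L(\partial R_n)\big).
\]
By Lemma \ref{l:near}(2), $\liminf A(R_n)\ge a$. It follows that $L(\partial D_n)\to L(\partial D)$, so Lemma \ref{l:near}(3) applies. The action is a line integral, and therefore
\begin{equation}\label{eq:C2}
A(\phi_wD_n)\to A(\phi_wD)\qquad\text{in }C^2(\{|w|\le\eps\}).
\end{equation}
Consequently, if a generic disc $D'$ is close to $D$ and has action at most slightly above $a$, then $A(\phi_wD')$ is concave in $w$. Moreover, the outer boundary of its image is uniformly close to $\partial D$ as a parametrized curve.

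\emph{Step 2: If $\delta$ is small, then for each $x\in\cU_\delta(D)\cap\cX^a$ there is $w$ with $|w|<\eps$ and $\cA(\phi_wx)\ge a$.}
Locally the action is the length of a Randers metric, so short solution arcs minimize it among all curves in a small ball with the same endpoints. Choose closely spaced parameters $s_1,\dots,s_N$ along $\partial D$. For small $\mathbf y\in\mathbb R^N$, let $F(\mathbf y)$ be the action of the disc bounded by the short solution arcs through the points $(s_j,y_j)$. As in the usual theory of broken geodesics, $0$ is a nondegenerate critical point of $F$ of index $i$, and $F(0)=a$.

Put $Tw=(w(s_j))_j$. Since $F(Tw)\le A(\phi_wD)$, the Hessian of $F$ is negative definite on $TW$, and this space has dimension $i$. Its orthogonal complement $P$ with respect to the Hessian is a positive subspace. So $\mathbb R^N=TW\oplus P$, and $F\ge a$ on $P$ near $0$.

For $x\in\cX^a$ close to $D$ put
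\[
y_j(x)=\max\{y:\ (s_j,y)\in Z(x)\}.
\]
By Step 1 these numbers are defined and small. Let $D_n\to x$ be generic discs with $A(D_n)\to\cA(x)$, and let $R_n$ be their images. The points $(s_j,y_j(x))$ can be reached from outside without meeting $Z(x)$. So they are limits of points of $\partial\hat R_n$, and by Step 1 these occur in the correct cyclic order. Comparing with short solution arcs, and using Lemma \ref{l:fold}, we get
\begin{equation}\label{eq:lower}
\cA(x)\ge\liminf A(\hat R_n)\ge F(\mathbf y(x)).
\end{equation}
Now choose $w$ such that $\mathbf y(x)+Tw\in P$. It is small if $\delta$ is small. If $\cA(\phi_wx)<a$, then \eqref{eq:lower} applies to $\phi_wx$. Since $\mathbf y(\phi_wx)=\mathbf y(x)+Tw$, it gives $\cA(\phi_wx)\ge a$, a contradiction.

\emph{Step 3: Descent along $W$.}
Put $\mathcal O=\cU_\delta(D)\cap\cX^b$. For fixed $w$, the condition $\cA(\phi_wx)>b$ is open in $x$. By Step 2 and a partition of unity, there is a continuous map $w:\mathcal O\to W$ such that each $w(x)$ is a convex combination of vectors of norm less than $\eps$ satisfying this condition at $x$.

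Let $D_n\to x$ be generic discs with $A(D_n)\to\cA(x)\le b$. By concavity,
\[
\liminf A(\phi_{w(x)}D_n)>b .
\]
In particular $w(x)\ne0$, so $\mathcal O$ is empty if $i=0$. Otherwise put $e(x)=-\eps\,w(x)/|w(x)|$. By concavity again, $A(\phi_{\tau e(x)}D_n)\le A(D_n)$ for $0\le\tau\le1$ and large $n$. So the inclusion of $\mathcal O$ is homotopic, within $\cX^b$, to the map $x\mapsto\phi_{e(x)}x$.

\emph{Step 4: Contraction.}
We contract $\mathcal O$ to a point $x_0$ inside $\cU_{4\delta}(D)\cap\cX^{a+C\delta}$. First we dilate $x$ to $x^{2\delta}$, which raises $\cA$ by at most $4\pi\delta$. There are now morphisms
\[
D^\delta\to x^{2\delta}\to D^{3\delta},
\]
whose composition is the inclusion, and the base point lies in the image of $D^\delta$.

Let $\zeta(y)$ be a cutoff function that vanishes for $y\le\delta$ and is positive and nondecreasing on $(\delta,4\delta)$. Let $\psi_\tau$ be the flow of $-\zeta(y)\partial_y$. The curves $y=\mathrm{const}$ are convex, so $\psi_\tau$ does not increase lengths in $D^{4\delta}$. It moves points by at most $3\delta$. Hence it raises the action of a disc by at most $C\delta$ times its boundary length, which is at most $A/\theta_0$. As $\tau\to\infty$, the domains $\psi_\tau x^{2\delta}$ converge uniformly to $D^\delta$, with base point depending continuously on $x$. Finally we move the base point to a fixed one.

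Apply $\phi_{e(x)}$ to this contraction. If $\delta$ is small, then by \eqref{eq:drop} and \eqref{eq:C2} the resulting homotopy stays in $\cX^{a-\theta\eps^2/2}$. It ends at $x\mapsto\phi_{e(x)}x_0$, which factors through the sphere $\{|w|=\eps\}$. All these homotopies stay in $\cU_{\delta'}(D)$.
\end{proof}

\section{Existence results}\label{s:exist}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that there are only finitely many oriented Alexandrov embedded solutions. By Lemma \ref{l:disc}(2), different discs of positive action bounded by solutions have different boundaries. So it suffices to count such discs.

Let $\mathrm{ev}:\cX\to M$ be the projection of the base point. Let $\vartheta:[0,\infty]\to[0,1]$ be continuous, equal to $0$ on $[0,\rho]$ and to $1$ on $[2\rho,\infty]$. Then
\[
\Theta=(\mathrm{ev},\vartheta\circ\size):(\cX,\cY)\to(M\times[0,1],M\times\{0,1\})
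\]
is a map of pairs. For $b\ge\rho/2$ let
\[
I(b)=\Theta_*H_*(\cX^b,\cY)\subset H_*(M\times[0,1],M\times\{0,1\})\cong H_{*-1}(M).
\]
For $b<\rho$, the map $\Theta$ sends $\cX^b$ into $M\times\{0,1\}$ by \eqref{eq:small}. So $I(b)=0$.

For large $b$, $I(b)$ is the whole homology. To see this, take a metric of constant curvature on $M$, and consider its balls in $\tilde M$, pointed at their centres. The small ones lie in $\cY_0$. The large ones contain a translate of the heavy disc of Lemma \ref{l:curv}, so they lie in $\cH$. This gives a map of $(M\times[0,1],M\times\{0,1\})$ into some $(\cX^b,\cY)$, whose composition with $\Theta$ is homotopic to the identity.

\emph{Three solutions.}
For $0\ne\alpha\in H_*(M)$ put
\[
a(\alpha)=\inf\{b:\ \alpha\in I(b)\}\in[\rho,\infty).
\]
Let $a=a(\alpha)$. If $\cK_a$ were empty, Lemma \ref{l:deform} would give $I(a+\eta)=I(a-\eta)$, which is impossible. So $a$ is the action of a disc bounded by a solution.

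By Lemma \ref{l:near}(1), for small $\delta$ the set $\cU_\delta\cap\cX$ is a disjoint union of finitely many sets $\cU_\delta(D)$. On each of them $\mathrm{ev}$ factors through the disc $\Sigma$. Hence, for $\omega\in H^1(M)$, the class $\mathrm{ev}^*\omega$ is represented by a cocycle that vanishes on $\cU_\delta$. The cap product of this cocycle with a cycle $z_1+z_2$ from Lemma \ref{l:deform} lies in $\cX^{a-\eta}$. Therefore
\[
a(\alpha\cap\omega)<a(\alpha)\qquad\text{if }\alpha\cap\omega\ne0 .
\]
Since $M$ has positive genus, there are $\omega_1,\omega_2\in H^1(M)$ with $\omega_1\cup\omega_2\ne0$. The classes $[M]$, $[M]\cap\omega_1$ and $[M]\cap(\omega_1\cup\omega_2)$ give three solutions with different actions.

\emph{The nondegenerate case.}
We first arrange that every light disc of positive action bounded by a solution is strictly light. Let $\gamma_1,\dots,\gamma_N$ be the oriented Alexandrov embedded solutions. Let $\psi\ge0$ be a smooth function whose zero set is the union of their images, and put $k_\tau=k+\tau\psi$ for $\tau>0$. The hypotheses of the theorem hold for $k_\tau$. The $\gamma_j$ remain nondegenerate solutions, since $\psi$ and $d\psi$ vanish along them.

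For small $\tau$, every solution for $k_\tau$ that bounds a $k_\tau$-light disc is one of the $\gamma_j$. Indeed, such a disc is light for $k$ and satisfies $G\ge0$, with $G$ computed for $k$. So its boundary has bounded length by \eqref{eq:G}. As $\tau\to0$, these boundaries subconverge in $C^2$ to a solution for $k$, which is some $\gamma_j$ by Lemma \ref{l:disc}(1). By nondegeneracy and the implicit function theorem, they eventually coincide with $\gamma_j$.

For a fixed disc, the infimum of $\int|\nabla f|\big/\int k_\tau f$ over $f\ge0$ is attained by a function of bounded variation. As $\psi>0$ almost everywhere, the infimum is strictly decreasing in $\tau$. So we can choose a small $\tau$ for which it differs from $1$ on each of the finitely many discs of positive action bounded by the $\gamma_j$. We replace $k$ by this $k_\tau$. The sets $\cK_a$ then consist of strictly light discs bounded by some of the $\gamma_j$.

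Let $n_a$ be the number of discs in $\cK_a$, and put $I(a^-)=\bigcup_{b<a}I(b)$. We claim that, for small $\eta$,
\begin{equation}\label{eq:jump}
\dim I(a+\eta)-\dim I(a^-)\le n_a .
\end{equation}
Choose $\delta'$ as in Lemma \ref{l:near}(1), then $\delta$ as in Lemma \ref{l:local}, and then $\eta$ as in Lemma \ref{l:deform}. Take $n_a+1$ homogeneous classes in $I(a+\eta)$, and represent each by a cycle $z_1+z_2$. The chain $\partial z_1$ lies in $\cU_\delta\cap\cX^{a-\eta}$, and its part in each $\cU_\delta(D)$ is a reduced cycle. The reduced homology of a sphere is one dimensional. So by Lemma \ref{l:local} there is a nontrivial linear combination of our cycles for which $\partial z_1=\partial z_1'$, where $z_1'$ is a chain in $\cU_{\delta'}\cap\cX^{b'}$ and $b'<a$.

The cycle $z_1-z_1'$ has only components of positive degree, and $\Theta$ is null-homotopic on each $\cU_{\delta'}(D)$. Hence $z_1'+z_2$ and $z_1+z_2$ have the same image under $\Theta_*$. So this linear combination lies in $I(a^-)$, which proves \eqref{eq:jump}.

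The dimension of $I(b)$ increases from $0$ to $\dim H_*(M)=4-\chi(M)$. Summing \eqref{eq:jump} over its jumps gives $N\ge4-\chi(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We perturb the constant curvature problem, as in \cite[Secs.~4--6]{S}. Let $K\equiv0$ or $K\equiv-1$, and let $k=k_0+\eps f$ with $k_0>2$. For $\eps=0$ the oriented Alexandrov embedded solutions are the circles of radius $r=r(k_0)$, and $r\to0$ as $k_0\to\infty$. The periodic solutions of their Jacobi equation are the first harmonics. So the circles form a nondegenerate critical manifold of $A$, parametrized by their centres in $M$.

Every disc satisfies $-\int_DK\le L(\partial D)$. For $K\equiv-1$ this follows from the divergence theorem, applied to the gradient of a Busemann function. Hence $G(D)=0$ bounds the length of the oriented Alexandrov embedded solutions. By Lemma \ref{l:disc}(1), they approach the circles as $\eps\to0$.

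For small $\eps$, the Lyapunov--Schmidt reduction therefore identifies these solutions with the critical points of a function on $M$, and it preserves nondegeneracy. This function has the form
\[
p\mapsto\mathrm{const}-\eps\int_{B(p,r)}f+O(\eps^2)
\]
in every $C^l$ norm. Subtract the constant and divide by $-\eps|B(p,r)|$. Taking first $k_0$ large and then $\eps$ small, we obtain a function $F$ that is as close to $f$ in $C^l$ as we wish. This is uniform for $f$ in a bounded subset of a finite dimensional space. Choosing for $f$ a Morse function with $4-\chi(M)$ critical points proves the second assertion.

For the first assertion put $m=3-\chi(M)$. The surface $M$ is obtained from a $2m$-gon by identifying opposite sides, and this leaves two vertices. It carries the standard function $f_0$ with exactly three critical points: a nondegenerate maximum and minimum at the two vertices, and a saddle $\operatorname{Re}z^m$ at the centre. Let $f=f_0+\zeta P$, where $P$ is a real polynomial of degree at most $m$ in $\operatorname{Re}z$ and $\operatorname{Im}z$, and $\zeta$ is a cutoff function equal to $1$ near the saddle.

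The $m$-jet of $F-f_0$ at the saddle equals $P+o(1)$, uniformly for $|P|\le1$, and it depends continuously on $P$. By Brouwer's theorem it vanishes for some $P=o(1)$. For this $P$, the function $F-f_0$ is small in $C^{m+1}$, and its gradient near the saddle is at most $o(1)|z|^m$. Since $|\nabla\operatorname{Re}z^m|=m|z|^{m-1}$ in the coordinate $z$, the function $F$ has exactly three critical points.
\end{proof}

\end{document}
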